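# The Communication Optimality of Operator Splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** A splitting scheme minimizes a sum of convex functions by working on one function at a time and passing a vector between the subproblems. The lower bounds showing that such schemes are optimal assume that the functions are accessed through gradients or proximal maps, or that the iterates stay in a prescribed span. They leave open whether some other way of decomposing the problem could pass far less information.

This paper removes these assumptions. Each function is given to an agent with unlimited computing power, and the agents may exchange arbitrary randomized messages in any number of rounds. For four standard problem classes in $\mathbb R^d$, we prove that $\Omega(dK)$ bits are necessary, where $K$ is the iteration count of the best splitting scheme. The bound holds whenever the condition number and the inverse accuracy are at most a small power of $d$, and Peaceman–Rachford splitting with rounded messages attains it up to logarithmic factors. For example, two quadratics with condition number $\kappa\lesssim(d/\log d)^{2/3}$ require $\Omega(d\sqrt\kappa)$ bits.

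As a consequence, convex minimization to inverse polynomial accuracy requires $\Omega(d^{4/3}/\log^{1/3}d)$ bits. To our knowledge, this is the first lower bound that is polynomially larger than $d$ for this problem, which Tsitsiklis and Luo posed in 1987. We also obtain round lower bounds for long messages and a pass–memory tradeoff for linear systems.

## 1 Introduction

Davis and Yin [5] solve the problem

$$\operatorname*{minimize}_{x\in\mathbb R^d}\quad f(x)+g(x)+h(x),\tag{1.1}$$

where $f,g,h$ are convex and $h$ is smooth, by iterating the operator

$$T=I-\mathbf{prox}_{\gamma g}+\mathbf{prox}_{\gamma f}\circ\big(2\,\mathbf{prox}_{\gamma g}-I-\gamma\nabla h\circ\mathbf{prox}_{\gamma g}\big).$$

No step involves two of the functions. The subproblems interact only through a few vectors per iteration. Davis and Yin observe that very few basic schemes of this kind are known, and they derive sharp rates for theirs. This raises a question about splitting as a whole: **can any method that keeps the functions separate do substantially better?**

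We study the question without restricting the subproblems. Alice knows $f$, Bob knows $g$, and $h=0$. Each may compute anything at all, and we count only the bits that they exchange. Every splitting scheme gives such a protocol once its vectors are rounded. For instance, iterating $2T-I$ gives the following.

**Algorithm 1** (Peaceman–Rachford splitting with rounding). Set $z^0=0$, a stepsize $\gamma>0$, and a rounding accuracy. For $i=0,1,\dots$, iterate:

1. Bob sends $s^i$, a rounding of $2\,\mathbf{prox}_{\gamma g}(z^i)-z^i$;
2. Alice sends $z^{i+1}$, a rounding of $2\,\mathbf{prox}_{\gamma f}(s^i)-s^i$.

At the end, Alice outputs $\mathbf{prox}_{\gamma f}(s^i)$.

If $f$ and $g$ are smooth and strongly convex with condition number $\kappa$, Algorithm 1 reaches constant relative accuracy with $d\sqrt\kappa$ bits, up to logarithmic factors. The model also contains variable metrics, Newton-type subproblems, sketching, compression, and protocols in which the agents alternate single bits. None of them improves on this count by more than logarithmic factors. The general statement is Theorem 1.2, and its simplest case is the following.

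**Theorem 1.1** (Optimality of splitting, simple version). *There is an absolute constant $c>0$ with the following property. Let $d\ge12$ and $1/c\le\kappa\le c\,(d/\log d)^{2/3}$. Let $f$ and $g$ range over the quadratics with Hessians between $I$ and $\kappa I$ whose sum has a minimizer $x^\ast$ in the unit ball. Every randomized protocol that, on each such pair, returns a point within distance $c$ of $x^\ast$ with probability at least $2/3$ exchanges at least*

$$\boxed{c\,d\sqrt\kappa\ \text{ bits.}}$$

### 1.1 Existing lower bounds

*Restricted algorithms.* The classical lower bounds concern gradient oracles [15, 16]. Woodworth and Srebro [25] allow proximal oracles, and Braverman et al. [2] treat matrix–vector products. Ryu [20] and Malitsky and Tam [12] bound the number of variables that a resolvent splitting must store. Arjevani and Shamir [1] and Scaman et al. [22] bound the number of rounds in distributed optimization under span assumptions on the local computations. Without such an assumption, [1] treats a single round. Accelerated forms of three-operator splitting continue to be developed; see [21].

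*Unrestricted algorithms.* Tsitsiklis and Luo [23] introduced the two-agent model. For Lipschitz convex functions and accuracy $\varepsilon$, their lower and upper bounds are of order $d$ and $d^2$, respectively, up to factors logarithmic in $d/\varepsilon$. Korhonen and Alistarh [11] extend the near-linear lower bound to many agents. Quadratic lower bounds are known for linear algebra on integer data that may be exponentially ill-conditioned [3, 7, 24], and for one-pass algorithms [4].

There is a reason why the bounds for well-conditioned problems have stayed near $d$. A rounded primal–dual solution has about $d\log(1/\varepsilon)$ bits, and each agent can check it alone. Counting solutions, or bounding the size of the input rectangles on which one answer is correct, therefore cannot give much more than $d\log(1/\varepsilon)$. A larger bound must show that this short certificate is expensive to find.

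### 1.2 Communication guarantees

Let $f,g:\mathbb R^d\to\mathbb R$ be convex, let $F=f+g$ have a minimizer $x^\ast$, and let $\hat x$ denote the output. We consider four classes. In each, $K$ is the order of the best known iteration count.

1. **Lipschitz functions.** The functions $f$ and $g$ are $G$-Lipschitz and $\|x^\ast\|\le R$. The goal is $F(\hat x)-F(x^\ast)\le\varepsilon GR$. Here $K=1/\varepsilon$, which is the ergodic rate of [5].
2. **Strongly convex functions.** The functions $f-\frac\mu2\|\cdot\|^2$ and $g-\frac\mu2\|\cdot\|^2$ are convex and $G$-Lipschitz. The goal is $\|\hat x-x^\ast\|\le\varepsilon G/\mu$. Here $K=1/\varepsilon$, which is the accelerated rate of [5].
3. **Smooth functions.** The gradients of $f$ and $g$ are $L$-Lipschitz, $\|x^\ast\|\le R$, and $\|\nabla f(0)\|\le LR$. The goal is $F(\hat x)-F(x^\ast)\le\varepsilon LR^2$. Here $K=1/\sqrt\varepsilon$.
4. **Smooth, strongly convex functions.** In addition to the assumptions of class 3, $f$ and $g$ are $(L/\kappa)$-strongly convex. The goal is $\|\hat x-x^\ast\|\le\varepsilon R$. Here $K=\sqrt\kappa\log(1/\varepsilon)$.

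Put $Q=K$ in classes 1–3 and $Q=\sqrt\kappa/\varepsilon^2$ in class 4. A protocol *solves* a class if it meets the goal with probability at least $2/3$ on each instance.

**Theorem 1.2** (Optimality of splitting). *There is an absolute constant $c>0$ with the following property. Let $d\ge 12$, $\varepsilon\le c$, and $Q^3\log d\le cd$. In class 4, assume also that $\kappa\ge1/c$. Then, in each class:*

1. *every protocol that solves the class exchanges at least $c\,dK$ bits;*
2. *every protocol that solves the class with at most $c\,d^2/(Q^2\log d)$ bits uses at least $cK$ rounds;*
3. *a deterministic protocol based on Algorithm 1 solves the class with $O(dK\log^2Q)$ bits.*

*In classes 3 and 4, the lower bounds hold already for quadratic functions.*

Taking $1/\varepsilon$ of order $(d/\log d)^{1/3}$ in class 1 gives the bound $\Omega(d^{4/3}/\log^{1/3}d)$. Restricting the functions to a cube and rescaling changes $\varepsilon$ by a factor polynomial in $d$, so the bound also holds in the setting of [23]. Part 2 removes the span assumption from the round lower bounds of [1] for quadratics, in the stated range. It needs some limit on the number of bits, because a quadratic can be sent whole in about $d^2$ numbers.

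### 1.3 Outline of the argument

Alice and Bob hold random unitary matrices $U$ and $V$. The solution is a weighted sum of the chain $b,\ Ub,\ VUb,\ UVUb,\dots$. All vectors of the chain live in one space, so the length of the chain costs no dimensions.

We measure how well the transcript predicts each vector from its predecessors, and we split the transcript into old bits and a new block of about $d$ bits. Knowledge that comes from the old bits can move along the chain, but essentially cannot grow. Knowledge that comes from the new block is at least halved at each step. So each block advances the protocol by a bounded number of steps.

Following a chain that alternates between two agents is the idea of pointer chasing [17, 26]. Random rotations and concentration of measure were used in communication complexity by Raz [19] and by Klartag and Regev [10]. Our separation of well-known directions from diffuse ones is in the spirit of lifting theorems [9], and the conversion of entropy into a coupling goes back to Marton [13]. The new ingredient is the recursion in Proposition 3.1.

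### 1.4 Definitions, notation and some facts

A *protocol with $N$ bits* is a binary tree of depth $N$. At each node a designated agent sends a bit, which is a measurable function of that agent's input and a shared random string. At a leaf, Alice outputs any measurable function of her input and the random string. The output is not charged. Our classes are symmetric up to constants, so the choice of Alice is immaterial. A protocol has *$r$ rounds* if its bits form $r$ messages sent alternately.

A *partial transcript* $\Pi$ is the node reached under a fixed stopping rule, such as "after $s$ bits" or "after $r$ messages." It takes at most $2^N$ values. When the random string is fixed, the input pairs that lead to a given node form a product set.

We write $P_W$ for the orthogonal projection onto $W$, $P_W^\perp=I-P_W$, and $\|\cdot\|_F$ for the Frobenius norm. For a positive semidefinite matrix $\Sigma$, let $\operatorname{tr}_H\Sigma$ be the sum of its $H$ largest eigenvalues. By Ky Fan's principle,

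$$\operatorname{tr}_H\Sigma=\max_{\dim W\le H}\operatorname{tr}(P_W\Sigma).$$

Eigenvectors are always chosen measurably. The letter $C$ denotes absolute constants, and $\mathrm{KL}$ denotes relative entropy in nats.

Let $\nu$ be Haar measure on the unitary group $\mathbb U(m)$. There is an absolute constant $c_0\in(0,1]$ for which the following two facts hold.

- **Concentration.** If $\Phi$ is $\sigma$-Lipschitz for $\|\cdot\|_F$, then for all $u\ge0$,
$$\nu\{\Phi\ge\mathbb E_\nu\Phi+u\}\le e^{-c_0mu^2/\sigma^2}.\tag{1.2}$$
- **Transport.** For every probability measure $\nu'$ on $\mathbb U(m)$, there is a coupling of $X\sim\nu'$ and $X'\sim\nu$ such that
$$\mathbb E\|X-X'\|_F^2\le\frac{\mathrm{KL}(\nu'\,\|\,\nu)}{c_0m}.\tag{1.3}$$

Both follow from the logarithmic Sobolev inequality on $\mathbb U(m)$, whose constant is $O(1/m)$ [14]. The first is stated in [14], and the second is then the Otto–Villani theorem [18]. They apply equally to the set of $n\times n$ unitaries with prescribed values on a subspace $W$, since this set is an isometric copy of $\mathbb U(n-\dim W)$.

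## 2 Motivation and Applications

All of our hard instances have the same solution in their first block. Let $n=\lfloor d/4\rfloor$, and identify $\mathbb R^{4n}$ with the space of pairs $x=(x_1,x_2)\in\mathbb C^n\times\mathbb C^n$. Any leftover coordinates enter only through the strongly convex quadratic term, if there is one.

Alice holds $U\in\mathbb U(n)$ and Bob holds $V\in\mathbb U(n)$. Fix a unit vector $b\in\mathbb C^n$ and an integer $k\ge2$. Put $\rho=1-1/k$ and

$$y:=(I-\rho VU)^{-1}b=\sum_{i\ge0}\rho^i(VU)^ib.\tag{2.1}$$

Theorem 3.1 shows that approximating $y$ takes $\Omega(nk)$ bits.

### 2.1 The two-set feasibility problem

The affine subspaces

$$\mathcal C_U=\{x:x_2=Ux_1\},\qquad\mathcal C_V=\{x:x_1=\rho Vx_2+b\}$$

meet only at $x^\ast=(y,Uy)$. Moreover, for every $x$,

$$\|x-x^\ast\|\le5k\big(\operatorname{dist}(x,\mathcal C_U)+\operatorname{dist}(x,\mathcal C_V)\big).\tag{2.2}$$

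To see this, put $r_1=x_2-Ux_1$ and $r_2=x_1-\rho Vx_2-b$. Their norms are at most $\sqrt2$ times the respective distances. We have

$$(I-\rho VU)(x_1-y)=r_2+\rho Vr_1,\qquad x_2-Uy=r_1+U(x_1-y).$$

Hence $\|x-x^\ast\|\le\|r_1\|+2k(\|r_1\|+\|r_2\|)$, which gives (2.2).

### 2.2 Least squares

Put $q=\sqrt\rho$ and

$$\begin{aligned}f(x)&=\tfrac{(1-q)^2}2\|x\|^2+q\|x_2-Ux_1\|^2,\\ g(x)&=\tfrac{(1-q)^2}2\|x\|^2+q\|x_1-Vx_2\|^2-2\operatorname{Re}\langle b,x_1-qVx_2\rangle+1.\end{aligned}\tag{2.3}$$

Both Hessians lie between $(1-q)^2I$ and $(1+q)^2I$, and $\nabla f(0)=0$. Since $1-q\ge1/(2k)$, the condition number is at most $16k^2$. Expanding the squares gives

$$f(x)+g(x)=\|x_2-qUx_1\|^2+\|x_1-qVx_2-b\|^2,$$

so the minimizer is $x^\ast=(y,qUy)$.

### 2.3 Application: multi-pass linear solvers

The system $x_1-qVx_2=b$, $\ x_2-qUx_1=0$ has condition number at most $4k$. Present its rows in a stream, with Bob's rows first. An algorithm that makes $p$ passes with $s$ bits of memory gives a protocol with at most $2ps$ bits. Theorem 3.1 with $t=1$ therefore yields the following.

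**Corollary 2.1.** *Suppose that $k$ exceeds an absolute constant and that $k^3\log n/n$ is below an absolute constant. A randomized streaming algorithm that solves every $2n\times2n$ complex linear system of condition number at most $4k$ to relative error $10^{-4}$, with probability at least $2/3$, satisfies $ps=\Omega(nk)$.*

Conjugate gradients on the normal equations uses $O(k)$ passes and stores $O(n)$ numbers. The corollary does not rely on long inputs: rounding each entry to $O(\log n)$ bits changes the solution negligibly.

### 2.4 Three or more functions

Suppose that the terms of (1.1), or of a longer sum, belong to different agents. Set all but two terms to zero, and let Alice simulate the idle agents. Theorem 1.2 then applies to the remaining two. In a network, it applies to the traffic across every cut that separates these two agents.

## 3 Lower bound theory

In this section, $U$ and $V$ are independent and Haar distributed on $\mathbb U(n)$. We fix a deterministic protocol with $N\ge1$ bits. Define

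$$v_0=b,\qquad v_{j+1}=\begin{cases}Uv_j,&j\text{ even},\\ Vv_j,&j\text{ odd}.\end{cases}$$

Thus $v_{2i}=(VU)^ib$. We say that Alice *owns* the even steps $j$ and that Bob owns the odd ones.

Fix a depth $J\ge1$ and set

$$\ell=\Big\lfloor\frac{c_0n}{16}\Big\rfloor,\quad D=\Big\lceil\frac{8N}{c_0n}\Big\rceil,\quad\Lambda=\lceil\log_2n\rceil,\quad H=J+2D(\Lambda+1),\quad\beta=\frac{21H}{c_0n}.\tag{3.1}$$

Until Theorem 3.1, we assume that $\ell\ge1$ and $H\le n/2$.

For a partial transcript $\Pi$, let $\mathcal F(\Pi,j)$ be the $\sigma$-field generated by $\Pi,v_1,\dots,v_j$. Define

$$\Sigma(\Pi,j)=\mathbb E\big[v_{j+1}v_{j+1}^\ast\,\big|\,\mathcal F(\Pi,j)\big],\qquad e(\Pi,j)=\mathbb E\operatorname{tr}_H\Sigma(\Pi,j)\in[0,1].$$

So $e(\Pi,j)$ is the largest expected fraction of $v_{j+1}$ that can be captured in $H$ dimensions by an observer who knows $\Pi$ and the earlier vectors.

**Lemma 3.1** (Independence).

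1. *Given $v_1,\dots,v_j$, the matrices $U$ and $V$ are independent. Each is uniform among the unitaries that agree with the steps $v_i\mapsto v_{i+1}$, $i<j$, owned by its agent.*
2. *Given $\mathcal F(\Pi,j)$, the matrices $U$ and $V$ are independent.*
3. *Consider the agent who does not own step $j$. If a unit vector $u$ is determined by $\mathcal F(\Pi,j)$ and this agent's matrix, then $\mathbb E|\langle u,v_{j+1}\rangle|^2\le e(\Pi,j)$. If $\Pi'$ is $\Pi$ followed by a message from this agent, then $e(\Pi',j)=e(\Pi,j)$.*

*Proof.* Part 1 follows by induction on $j$, because each step reveals one of the matrices on a vector that is already known. Part 2 holds because each value of $\Pi$ defines a product set. For part 3, note that $v_{j+1}$ is determined by $v_j$ and the owner's matrix. By part 2, conditioning further on the other matrix, or on a function of it, does not change $\Sigma(\Pi,j)$. ∎

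The next lemma selects the directions that we shall treat as fully known. Its proof is in Appendix A.

**Lemma 3.2** (Choice of a subspace). *Let $\Sigma\succeq0$ have trace $1$, and let $\dim W_0\le J$. There is a subspace $W\supseteq W_0$ with $\dim W\le H-1$ such that $\lambda:=\|P_W^\perp\Sigma P_W^\perp\|$ satisfies*

$$\operatorname{tr}(P_W\Sigma)+D\lambda\le\operatorname{tr}_H\Sigma+D/n.$$

The following proposition is the core of the paper. It matters that the two coefficients on its right side sum to exactly $1$. Otherwise the error $\beta$ would grow exponentially along the chain.

**Proposition 3.1** (One-step inequality). *Let $\Pi$ be a partial transcript, and let $\Pi'$ extend it by at most $\ell$ bits. For $0\le j<J$,*

$$e(\Pi',j+1)\le\tfrac12e(\Pi,j)+\tfrac12e(\Pi',j)+\beta.\tag{3.2}$$

*In particular, $e(\Pi,j+1)\le e(\Pi,j)+\beta$.*

*Proof.* We treat odd $j$. For even $j$, exchange the roles of $U$ and $V$. Write

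$$v=v_{j+1}=Vv_j,\quad\mathcal G=\mathcal F(\Pi,j),\quad\mathcal G'=\mathcal F(\Pi',j),\quad\Sigma=\Sigma(\Pi,j),\quad\Sigma'=\Sigma(\Pi',j).$$

Let $Y$ be the span of $H$ leading eigenvectors of $\Sigma(\Pi',j+1)$. It is determined by $\mathcal G'$ and $v$, and

$$e(\Pi',j+1)=\mathbb E\|P_YUv\|^2.$$

Apply Lemma 3.2 to $\Sigma$ and $W_0=\operatorname{span}\{v_0,\dots,v_j\}$. The resulting $W$ and $\lambda$ are $\mathcal G$-measurable. Put

$$v^\perp=P_W^\perp v,\qquad\lambda'=\|P_W^\perp\Sigma'P_W^\perp\|,\qquad m=n-\dim W\ge n/2.$$

*Step 1: an orthogonal decomposition.* Let $Y'$ be the orthogonal complement of $UW$ in $Y+UW$. It has dimension at most $H$, and it is determined by $\mathcal G'$, $v$, and the restriction $U|_W$. Since $U$ is unitary,

$$\|P_YUv\|^2\le\|P_{Y+UW}Uv\|^2=\|P_Wv\|^2+\|P_{Y'}Uv^\perp\|^2.\tag{3.3}$$

*Step 2: the old bits.* Let $\mathcal H$ be generated by $\mathcal G$ and $U|_W$. Let $\nu$ be the uniform measure on the unitaries that agree with $U$ on $W$. Let $p$ be the conditional probability, given $v_1,\dots,v_j$, of the observed value of $\Pi$.

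The law of $U$ given $\mathcal G$ has density at most $1/p$ with respect to its law given $v_1,\dots,v_j$. By Lemma 3.1 and the inclusion $W\supseteq W_0$, conditioning the latter law on $U|_W$ produces $\nu$. The chain rule for relative entropy gives

$$\mathbb E\big[\mathrm{KL}(\operatorname{law}(U\mid\mathcal H)\,\|\,\nu)\,\big|\,\mathcal G\big]\le\log(1/p).$$

Apply (1.3) conditionally on $\mathcal H$. Using $U$, $\mathcal G$, and fresh randomness, we obtain a matrix $U'$ such that

$$\operatorname{law}(U'\mid\mathcal H)=\nu,\qquad\mathbb E\big[\|U-U'\|_F^2\,\big|\,\mathcal G\big]\le\frac{2\log(1/p)}{c_0n}.$$

By Lemma 3.1 and this construction, the pair $(U,U')$ is independent of $V$ given $\mathcal G$, and also given $\mathcal G'$. The same is then true with $v$ in place of $V$. Therefore

$$\mathbb E\|(U-U')v^\perp\|^2=\mathbb E\operatorname{tr}\big((U-U')P_W^\perp\Sigma P_W^\perp(U-U')^\ast\big)\le\frac2{c_0n}\mathbb E\big[\lambda\log(1/p)\big].$$

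Since $\Pi$ has at most $2^N$ values, $\Pr[\log(1/p)>N+u]\le e^{-u}$ for $u\ge0$. Hence $\mathbb E(\log(1/p)-N)_+\le1$. As $\lambda\le1$, we obtain

$$\mathbb E\|(U-U')v^\perp\|^2\le\frac2{c_0n}\big(N\,\mathbb E\lambda+1\big).\tag{3.4}$$

*Step 3: the new bits.* Given $\mathcal G$, the extension $\Pi'$ has at most $2^\ell$ possible values $\pi$. For each of them, let $p_\pi$ be the law of $v$ given $\mathcal G$ and $\Pi'=\pi$. Let $\lambda'_\pi$ and $Y'_\pi(v)$ be the corresponding values of $\lambda'$ and $Y'$. For a matrix $X$, define

$$\Phi_\pi(X)=\Big(\int\big\|P_{Y'_\pi(v)}XP_W^\perp v\big\|^2\,p_\pi(dv)\Big)^{1/2}.$$

The functions $\Phi_\pi$ are determined by $\mathcal H$. Since $v$ is independent of $(U,U')$ given $\mathcal G'$,

$$\mathbb E\|P_{Y'}U'v^\perp\|^2=\mathbb E\,\Phi_{\Pi'}(U')^2.$$

Each $\Phi_\pi$ is a seminorm with $\Phi_\pi(X)^2\le\lambda'_\pi\|X\|_F^2$, so it is $\sqrt{\lambda'_\pi}$-Lipschitz. For $X\sim\nu$ and fixed $v$, the vector $Xv^\perp$ is uniform on a sphere of radius at most $1$ in the $m$-dimensional space $(UW)^\perp$. Thus $\mathbb E_\nu\Phi_\pi^2\le H/m$. Put

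$$Z=\max_\pi\frac{\big(\Phi_\pi(U')-\sqrt{H/m}\big)_+^2}{\lambda'_\pi},$$

where terms with $\lambda'_\pi=0$ are read as $0$. By (1.2) and a union bound,

$$\Pr[Z>u\mid\mathcal H]\le2^\ell e^{-c_0nu/2}.$$

Consequently $Z':=(c_0nZ/2-\ell)_+$ satisfies $\mathbb EZ'\le1$. Since $\lambda'\le1$,

$$\Phi_{\Pi'}(U')^2\le\frac{2H}m+2\lambda'Z\le\frac{4H}n+\frac4{c_0n}\big(\ell\lambda'+Z'\big).$$

Taking expectations gives

$$\mathbb E\|P_{Y'}U'v^\perp\|^2\le\frac{4H}n+\frac4{c_0n}\big(\ell\,\mathbb E\lambda'+1\big).\tag{3.5}$$

*Step 4: conclusion.* We have

$$\|P_{Y'}Uv^\perp\|^2\le2\|(U-U')v^\perp\|^2+2\|P_{Y'}U'v^\perp\|^2.$$

By (3.1), $4N/(c_0n)\le D/2$ and $8\ell/(c_0n)\le1/2$. So (3.3)–(3.5) give

$$e(\Pi',j+1)\le\mathbb E\|P_Wv\|^2+\frac D2\mathbb E\lambda+\frac12\mathbb E\lambda'+\frac{8H}n+\frac{12}{c_0n}.$$

The subspace $W$ is measurable with respect to both $\mathcal G$ and $\mathcal G'$. Therefore

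$$\mathbb E\|P_Wv\|^2=\tfrac12\mathbb E\operatorname{tr}(P_W\Sigma)+\tfrac12\mathbb E\operatorname{tr}(P_W\Sigma').$$

Lemma 3.2 gives $\operatorname{tr}(P_W\Sigma)+D\lambda\le\operatorname{tr}_H\Sigma+D/n$. Since $\dim W\le H-1$, Ky Fan's principle gives $\operatorname{tr}(P_W\Sigma')+\lambda'\le\operatorname{tr}_H\Sigma'$. Finally,

$$\frac D{2n}+\frac{8H}n+\frac{12}{c_0n}\le\beta.$$

This proves (3.2). The last assertion is the case $\Pi'=\Pi$. ∎

Iterating the inequality bounds the speed at which a protocol moves along the chain.

**Proposition 3.2** (Finite speed of propagation). *Let $\Pi$ be the complete transcript, and let $j\le J$.*

1. *If $j\ge4\lceil N/\ell\rceil$, then $e(\Pi,j)\le e^{-j/8}+(j+1)\beta$.*
2. *If the protocol has $r\le j$ rounds, then $e(\Pi,j)\le(j+1)\beta$.*

*Proof.* The vector $v_1$ is uniform on the sphere, so $e(\emptyset,0)=H/n\le\beta$. Proposition 3.1 then gives $e(\emptyset,j)\le(j+1)\beta$.

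Part 1: Let $\Pi_s$ consist of the first $\min\{s\ell,N\}$ bits, and let $B_j$ be the number of heads in $j$ fair coin tosses. We claim that

$$e(\Pi_s,j)\le\Pr[B_j<s]+(j+1)\beta.$$

We have just proved this for $s=0$. It is trivial when $j=0$ and $s\ge1$. The other cases follow by induction on $j$ from (3.2) and the identity

$$\Pr[B_{j+1}<s]=\tfrac12\Pr[B_j<s-1]+\tfrac12\Pr[B_j<s].$$

Take $s=\lceil N/\ell\rceil$ and use Hoeffding's bound $\Pr[B_j\le j/4]\le e^{-j/8}$.

Part 2: Now let $\Pi_s$ consist of the first $s$ messages, and let $0\le i<J$. If the sender of message $s$ does not own step $i$, then Proposition 3.1 and Lemma 3.1 give

$$e(\Pi_s,i+1)\le e(\Pi_s,i)+\beta=e(\Pi_{s-1},i)+\beta.$$

Otherwise the sender does not own step $i+1$, and

$$e(\Pi_s,i+1)=e(\Pi_{s-1},i+1)\le e(\Pi_{s-1},i)+\beta.$$

Hence $e(\Pi_r,j)\le e(\emptyset,j-r)+r\beta\le(j+1)\beta$. ∎

We also need to know that the vectors $v_{2i}$ are nearly orthogonal. The proof is in Appendix A.

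**Lemma 3.3** (Near orthogonality). *For $l\in\mathbb Z$, put $\xi_l=\langle(VU)^lb,b\rangle$. Then $\xi_0=1$, and $\mathbb E\xi_l=0$ for $l\ne0$. For every absolutely summable sequence $(\psi_l)$,*

$$\mathbb E\Big|\sum_l\psi_l\xi_l-\psi_0\Big|^2\le\frac2n\sum_l|\psi_l|^2.$$

**Theorem 3.1** (Main lower bound). *There are absolute constants $c_1>0$ and $k_0$ with the following property. Let $n\ge3$, $k\ge k_0$, and $t\ge1$ be integers with*

$$32^tk^3\log n\le c_1n.$$

*Consider a possibly randomized protocol with $N$ bits and output $\hat y\in\mathbb C^n$. Suppose that one of the following holds:*

1. *$N\le c_1tkn$;*
2. *$N\le c_1n^2/(32^tk^2\log n)$, and there are at most $tk$ rounds.*

*Then, with probability at least $0.9$, the vector $y$ in (2.1) satisfies*

$$\|y\|\le8\sqrt k\qquad\text{and}\qquad\|\hat y-y\|>\frac{4^{-t}\sqrt k}{80}.$$

*Proof.* Fix the random string, and add a dummy bit if $N=0$. Put $\theta=4^{-(t+1)}$ and $J=2(t+1)k$.

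By (3.1), $\beta\le C(tk+N/n)\log n/n$. Under either hypothesis,

$$kJ\beta\le Cc_1t^2\,32^{-t}.$$

Choose $c_1$ small and $k_0$ large. Then $\ell\ge c_0n/32\ge1$ and $H\le n/2$, and the number $\eta:=e^{-tk/8}+J\beta$ satisfies

$$k\eta\le10^{-5}\theta^2.\tag{3.6}$$

Under the first hypothesis, we also have $4\lceil N/\ell\rceil\le tk$.

Let $\mathcal I=\{tk,\dots,(t+1)k-1\}$ and $w=\sum_{i\in\mathcal I}v_{2i}$. Write $\hat y=\|\hat y\|u$, where $u$ is a unit vector determined by $U$ and the transcript. For $i\in\mathcal I$, the step $j=2i-1$ is owned by Bob and satisfies $tk\le j<J$. Lemma 3.1 and Proposition 3.2 give $\mathbb E|\langle u,v_{2i}\rangle|^2\le\eta$. Therefore

$$\mathbb E|\langle u,w\rangle|^2\le k^2\eta.$$

By Lemma 3.3, $\mathbb E\|w\|^2=k$ and $\mathbb E\|y\|^2=(1-\rho^2)^{-1}\le k$. Next,

$$\langle y,w\rangle=\sum_l\psi_l\xi_l,\qquad\psi_l=\sum_{i\in\mathcal I,\ i+l\ge0}\rho^{i+l}.$$

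Since $\rho^k\ge1/4$, we have $\psi_0\ge\theta k$. Young's convolution inequality gives $\sum_l\psi_l^2\le k^3$. By Lemma 3.3 and Chebyshev's inequality,

$$\Pr\Big[\operatorname{Re}\langle y,w\rangle<\tfrac34\theta k\Big]\le\frac{32k}{n\theta^2}\le\frac1{50}.$$

Apply Markov's inequality to the other three quantities. With probability at least $1-4/50$, all of the following hold:

$$\|y\|\le\sqrt{50k},\quad\|w\|\le\sqrt{50k},\quad|\langle u,w\rangle|\le k\sqrt{50\eta},\quad\operatorname{Re}\langle y,w\rangle\ge\tfrac34\theta k.$$

On this event, suppose that $\|\hat y-y\|\le\theta\sqrt k/20$. Then $\|\hat y\|\le8\sqrt k$, and (3.6) gives

$$\tfrac34\theta k\le|\langle\hat y,w\rangle|+\|\hat y-y\|\,\|w\|\le8k\sqrt{50k\eta}+\frac{\sqrt{50}}{20}\theta k<0.18\,\theta k+0.36\,\theta k.$$

This is a contradiction, so $\|\hat y-y\|>\theta\sqrt k/20$ on this event. Averaging over the random string completes the proof. ∎

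## 4 Communication rates

We now prove Theorem 1.2. Theorem 1.1 is the case of class 4 with a fixed $\varepsilon$.

Rescaling the variable and the objective preserves each goal, so we may choose the scale parameters freely. Set $R=12\sqrt k$. Apply Theorem 3.1 with $\hat y=\hat x_1$. For either instance of Section 2, it gives

$$\|x^\ast\|\le R\qquad\text{and}\qquad\|\hat x-x^\ast\|>4^{-t}R/960\tag{4.1}$$

with probability at least $0.9$.

In classes 1–3, take $t=1$ and $k=\lfloor10^{-5}K\rfloor$. In class 4, take

$$k=\lfloor\sqrt\kappa/4\rfloor,\qquad t=\Big\lfloor\log_4\frac1{960\varepsilon}\Big\rfloor.$$

In all four classes, $tk$ is at least a constant multiple of $K$, and $32^tk^2\le CQ^2$ and $32^tk^3\le CQ^3$. So, for small $c$, a protocol that violates part 1 or part 2 of Theorem 1.2 satisfies the hypotheses of Theorem 3.1.

It remains to check that, on the event (4.1), the instance belongs to the class and the output misses the goal. Since $0.9>1/3$, such a protocol does not solve the class.

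### 4.1 Nonsmooth functions

*Class 1.* Let $f=\operatorname{dist}(\cdot,\mathcal C_U)$ and $g=\operatorname{dist}(\cdot,\mathcal C_V)$, so that $G=1$. By (2.2) and (4.1),

$$F(\hat x)-F(x^\ast)>\frac R{19200\,k}\ge\varepsilon GR.$$

*Class 2.* Let $G=10\mu kR$ and

$$f=\tfrac\mu2\|\cdot\|^2+G\operatorname{dist}(\cdot,\mathcal C_U),\qquad g=\tfrac\mu2\|\cdot\|^2+G\operatorname{dist}(\cdot,\mathcal C_V).$$

Let $x^\ast=(y,Uy)$. When $\|x^\ast\|\le R$, inequality (2.2) gives

$$F(x)-F(x^\ast)\ge\Big(\frac G{5k}-2\mu R\Big)\|x-x^\ast\|=0$$

for all $x$. So $x^\ast$ is the minimizer. By (4.1),

$$\|\hat x-x^\ast\|>R/3840\ge10\varepsilon kR=\varepsilon G/\mu.$$

### 4.2 Smooth functions

Use the quadratics (2.3), for which $L=(1+q)^2\le4$.

*Class 3.* The function $F$ is $2(1-q)^2$-strongly convex. By (4.1),

$$F(\hat x)-F(x^\ast)\ge\frac{\|\hat x-x^\ast\|^2}{4k^2}>\frac{LR^2}{(15360\,k)^2}\ge\varepsilon LR^2.$$

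*Class 4.* The condition number is at most $16k^2\le\kappa$. By (4.1) and the choice of $t$, we have $\|\hat x-x^\ast\|>\varepsilon R$.

This proves parts 1 and 2 of Theorem 1.2.

### 4.3 Matching upper bounds

Part 3 combines known techniques. In class 4, Algorithm 1 needs $O(\sqrt\kappa\log(\kappa/\varepsilon))$ messages, each of $O(d\log(\kappa/\varepsilon))$ bits. The other classes reduce to class 4 by smoothing and regularization, which each agent performs alone. The details are in Appendix B.

## 5 Conclusion

We showed that operator splitting exchanges the optimal amount of information, up to logarithmic factors, in four basic classes of convex problems. The comparison is with all randomized protocols, so it covers splitting schemes that have not yet been invented.

The result requires $Q^3\log d\lesssim d$. The restriction arises because Proposition 3.2 accumulates an error of order $k^2\log n/n$, which must be small compared with $1/k$. We therefore narrow the gap of Tsitsiklis and Luo but do not close it. Up to logarithmic factors, the communication complexity of convex minimization at inverse polynomial accuracy lies between $d^{4/3}$ and $d^2$.

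## Appendix A: Proofs from Section 3

*Proof of Lemma 3.2.* Let $\sigma_1\ge\sigma_2\ge\cdots$ be the eigenvalues of the compression of $\Sigma$ to $W_0^\perp$. Let $a$ be the first element of $\{0,2D,\dots,2D(\Lambda-1)\}$ for which $\sigma_{a+2D}\ge\sigma_{a+1}/2$. If there is none, put $a=2D\Lambda$. In that case the eigenvalues have halved $\Lambda$ times, so $\sigma_{a+1}\le2^{-\Lambda}\le1/n$. In either case,

$$D\sigma_{a+1}\le\sigma_{a+1}+\dots+\sigma_{a+2D}+D/n.$$

Let $W$ be spanned by $W_0$ and the first $a$ eigenvectors. Then $\lambda=\sigma_{a+1}$ and $\dim W+2D\le H$. Adjoining the next $2D$ eigenvectors to $W$ and applying Ky Fan's principle gives

$$\operatorname{tr}(P_W\Sigma)+\sigma_{a+1}+\dots+\sigma_{a+2D}\le\operatorname{tr}_H\Sigma.$$

Combine the two inequalities. ∎

*Proof of Lemma 3.3.* The matrix $M=VU$ is Haar distributed. Multiplying it by a scalar $\omega$ of modulus $1$ preserves its law and multiplies $\xi_l$ by $\omega^l$. Hence $\mathbb E\,\xi_l\overline{\xi_{l'}}=0$ for $l\ne l'$. In particular, $\mathbb E\xi_l=0$ for $l\ne0$.

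The law of $M$ is invariant under conjugation, so we may take $b$ uniform on the sphere and independent of $M$. For a fixed matrix $X$, we then have

$$\mathbb E|\langle Xb,b\rangle|^2=\frac{|\operatorname{tr}X|^2+\|X\|_F^2}{n(n+1)}.$$

For $l\ne0$, it is known that $\mathbb E|\operatorname{tr}M^l|^2=\min\{|l|,n\}$ [6]. Therefore $\mathbb E|\xi_l|^2\le2/n$, and the claim follows from orthogonality. ∎

## Appendix B: Proof of part 3 of Theorem 1.2

*Class 4.* Let $\gamma=\sqrt\kappa/L$. Both maps $2\,\mathbf{prox}_{\gamma f}-I$ and $2\,\mathbf{prox}_{\gamma g}-I$ are contractions with factor $\tau=(\sqrt\kappa-1)/(\sqrt\kappa+1)$ [8]. Without rounding, Algorithm 1 has the stationary messages

$$z^\ast=x^\ast-\gamma\nabla f(x^\ast),\qquad s^\ast=x^\ast+\gamma\nabla f(x^\ast),$$

and $\mathbf{prox}_{\gamma f}(s^\ast)=x^\ast$. Since $\|\nabla f(x^\ast)\|\le2LR$, both messages have norm at most $3\sqrt\kappa R$.

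Round to accuracy $\delta=(1-\tau)\varepsilon R/2$. By induction, the $m$th message is within $3\sqrt\kappa R\,\tau^m+\varepsilon R/2$ of its stationary value. So $O(\sqrt\kappa\log(\kappa/\varepsilon))$ messages suffice. All vectors to be rounded lie in the ball of radius $7\sqrt\kappa R$. This ball has a $\delta$-net with at most $(21\sqrt\kappa R/\delta)^d$ points, so each message takes $O(d\log(\kappa/\varepsilon))$ bits.

*The other classes.* The Moreau envelope with parameter $\alpha$ of a $G$-Lipschitz convex function is $(1/\alpha)$-smooth and $G$-Lipschitz. It lies below the function and differs from it by at most $\alpha G^2/2$. Each agent makes the following change.

- In class 1, take the envelope with $\alpha=\varepsilon R/G$ and add $\frac{\varepsilon G}{2R}\|\cdot\|^2$. The new minimizer has norm $O(R)$ and objective error $O(\varepsilon GR)$. It suffices to find it within distance $\varepsilon R$.
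- In class 2, take the envelope of the Lipschitz part with $\alpha=\varepsilon^2/\mu$. The new minimizer has norm at most $G/\mu$ and lies within $\varepsilon G/\mu$ of $x^\ast$. It suffices to find it within distance $\varepsilon G/\mu$.
- In class 3, add $\frac{\varepsilon L}2\|\cdot\|^2$. The new minimizer has norm at most $R$ and objective error at most $\varepsilon LR^2$. It suffices to find it within distance $\sqrt\varepsilon R$.

In each case the new problem belongs to class 4 with $\kappa=O(K^2)$, and the required relative accuracy is of order $1/K$. Replacing $\varepsilon$ by a suitable constant multiple gives the stated goal with $O(dK\log^2K)$ bits. ∎
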